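\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\piN}{\pi_0^{\A^1}}
\newcommand{\piE}{\pi_0^{\A^1,\text{\rm \'et}}}
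\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title{$\A^1$-connected varieties are log rationally connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth quasi-projective complex variety which is $\A^1$-connected in the sense of Morel and Voevodsky is log rationally connected. In fact, log rational connectedness is equivalent to \'etale $\A^1$-connectedness, and to connectedness by chains of affine lines. For an arbitrary smooth quasi-projective complex variety, we identify the $\A^1$-connected component of a very general point with a fiber of a logarithmic rational quotient.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Two different classes of varieties are called $\A^1$-connected. In the homotopy theory of Morel and Voevodsky \cite{MV}, a smooth variety $U$ is \emph{$\A^1$-connected} if the sheaf $\piN(U)$ is a point, and we reserve the term for this notion. In birational geometry one asks instead that two general points of $U$ lie in the image of a single morphism $\A^1\to U$. Following \cite{Zhu}, we call such varieties \emph{log rationally connected}. See \cite{AM,AO} for the first theory, and \cite{KM,CZ19,Han} for the second.

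This paper compares the two notions for varieties which need not be proper. There are two main results. The first characterizes log rational connectedness in homotopical terms. The second describes the connected component of a very general point on any smooth variety. All varieties are irreducible, quasi-projective, and defined over $\CC$ unless stated otherwise.

\subsection{Connected varieties}

For a smooth \emph{projective} variety $X$, the comparison rests on two theorems. Asok and Morel proved that two points have the same image in $\piN(X)(\CC)$ exactly when they are joined by a chain of affine lines \cite[Section 2.4]{AM}. Koll\'ar, Miyaoka and Mori proved that if general points are joined by chains of rational curves, then they are joined by one rational curve \cite{KMM}.

Neither argument applies to open varieties. The sheaf $\piN(U)$ also sees the ghost homotopies of \cite{BHS}, which are given only locally on $\A^1$ and need not extend to morphisms $\A^1\to U$. Moreover, smoothing two affine lines which meet at a point of $U$ gives a curve with two places at infinity. Asok and Doran expressed the hope that every smooth $\A^1$-connected variety nevertheless carries many rational curves \cite[Section 2]{AD}. We consider the following strong form of this problem.

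\begin{question}\label{q:main}
Is every smooth $\A^1$-connected variety log rationally connected? Is this true at least when its points are joined by chains of affine lines?
\end{question}

The strongest earlier result that we know is due to Choudhury and Roy \cite{CR1,CR2}. They showed that a smooth $\A^1$-connected variety of positive dimension is dominated by a family of affine lines, and so has negative logarithmic Kodaira dimension. This gives an affine line through one general point. We answer both parts of Question \ref{q:main} in every dimension.

\begin{thm}\label{thm:main}
For a smooth variety $U$ the following are equivalent, with the terminology of Section \ref{ss:notations}.
\begin{enumerate}
\item The set $\piN(U)(\CC)$ has one element.
\item $U$ is weakly $\A^1$-connected.
\item $U$ is \'etale $\A^1$-connected.
\item Any two points of some dense open subset of $U$ are joined by a chain of $\A^1$-curves in $U$.
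\item $U$ is log rationally connected.
\item Every finite subset of $U(\CC)$ lies on one $\A^1$-curve.
\end{enumerate}
\end{thm}

\begin{corollary}\label{cor:main}
Let $U$ be a smooth $\A^1$-connected variety, for example an $\A^1$-contractible one. Then $U$ is log rationally connected, every finite subset of $U(\CC)$ lies on one $\A^1$-curve, and the manifold $U(\CC)$ is simply connected.
\end{corollary}

One cannot add $\A^1$-connectedness itself to the list in Theorem \ref{thm:main}. The complement of a smooth conic in $\PP^2$ satisfies (4), by means of the tangent lines, but it has fundamental group $\mathbb{Z}/2$. The implication (5)$\Rightarrow$(6) is the counterpart for affine lines of a recent theorem of Xu and Xu on complete very free curves in open varieties \cite{XX}.

\subsection{Connected components}

Campana \cite{Cam} and Koll\'ar--Miyaoka--Mori \cite{KMM} attached to a smooth projective variety its maximal rationally connected fibration. The next theorem constructs the analogous fibration for affine lines, and shows that it computes $\piN(U)(\CC)$ at very general points.

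\begin{thm}\label{thm:components}
Let $U$ be a smooth variety. There are a dense open subset $V\subset U$ and a dominant morphism $\varphi:V\to Q$ with the following property. For a very general point $x\in V$, the fiber $L$ of $\varphi$ through $x$ is smooth, irreducible, log rationally connected, and closed in $U$. Furthermore, for every $z\in U(\CC)$ the following are equivalent:
\begin{enumerate}
\item $z\in L$;
\item $x$ and $z$ lie on one $\A^1$-curve;
\item $x$ and $z$ are joined by a chain of $\A^1$-curves;
\item $x$ and $z$ have the same image in $\piN(U)(\CC)$;
\item $x$ and $z$ have the same image in $\piE(U)(\CC)$.
\end{enumerate}
\end{thm}

The main tool is the gluing construction of Section \ref{sec:glue}. Given a curve $h(t)$ and an affine line through each of its points, we move $h(t)$ along that line by an amount which is a \emph{polynomial} in $t$. No new place at infinity is created, and Runge's theorem lets us prescribe the polynomial approximately on large compact sets. We use this once to lift affine lines through a fibration, and once to merge two affine lines.

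Patching holomorphic sections by an implicit function theorem is a standard method of Oka theory, see \cite{For}. Rational curves were used to prove Runge approximation by Gournay \cite{Gou}. For approximation of sections of rationally connected fibrations see \cite{DGX,Wu}, and for integral sections see \cite{CZ18}. The results of these four papers are not used here.

\subsection{Notations}\label{ss:notations}

An \emph{$\A^1$-curve} on a variety $U$ is any morphism $\A^1\to U$, possibly constant. We write $x\sim z$ if there is an $\A^1$-curve $f$ with $f(0)=x$ and $f(1)=z$. By reparametrization, this means that $x$ and $z$ lie on one $\A^1$-curve. A \emph{family} of $\A^1$-curves is a morphism $M\times\A^1\to U$, and $\ev_t:M\to U$ is its restriction to $M\times\{t\}$. The variety $U$ is \emph{log rationally connected} if $(\ev_0,\ev_1):M\to U\times U$ is dominant for some family. The same definition is used over other algebraically closed fields.

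We denote by $\piN(U)$ and $\piE(U)$ the sheaves of connected components of $U$ in the Nisnevich and in the \'etale $\A^1$-homotopy category. As in \cite[Section 2.1]{AM}, the variety $U$ is \emph{\'etale $\A^1$-connected} if $\piE(U)$ is a point, and \emph{weakly $\A^1$-connected} if $\piN(U)(K)$ is a point for all algebraically closed fields $K\supset\CC$. We need only two formal properties of these sheaves, see \cite[\S 2.3]{MV} and \cite[Section 2.1]{AM}.
\begin{enumerate}
\item[(P1)] The natural maps $U\to\piN(U)$ and $U\to\piE(U)$ are epimorphisms of Nisnevich and of \'etale sheaves respectively. They identify the two ends of any homotopy $W\times\A^1\to U$.
\item[(P2)] Let $\cF$ be an \'etale sheaf of sets with $\cF(W)=\cF(W\times\A^1)$ for all smooth $W$. Then $\cF$ is $\A^1$-local, so every map $U\to\cF$ factors through both $\piN(U)$ and $\piE(U)$.
\end{enumerate}

\section{Gluing by polynomials}\label{sec:glue}

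Throughout this section, $\pi:Y\to\A^1$ is a smooth morphism of varieties.

\begin{definition}\label{def:datum}
A \emph{gluing datum} for $\pi$ consists of:
\begin{enumerate}
\item a smooth morphism of varieties $q:\overline S\to\PP^1$, and a morphism $G:S\times\A^1\to Y$ with $\pi G(\xi,s)=q(\xi)$, where $S=q^{-1}(\A^1)$;
\item a compact connected set $\Theta\subset\PP^1(\CC)$ containing $\infty$, and an open neighborhood $\Omega\neq\PP^1(\CC)$ of $\Theta$;
\item a holomorphic section $h$ of $\pi$ over $\CC\setminus\Theta$, a holomorphic section $\tau$ of $q$ over $\Omega$, and a locally constant function $\chi_0$ on $\CC\setminus\Theta$, such that
\[
G(\tau(t),\chi_0(t))=h(t)\qquad\text{for } t\in\Omega\setminus\Theta .
\]
\end{enumerate}
\end{definition}

Given such a datum, put $F=h^*T_{Y/\A^1}$ and $E=\tau^*T_{\overline S/\PP^1}$. The differential of $G(\,\cdot\,,\chi_0)$ is a bundle map $\gamma:E\to F$ over $\Omega\setminus\Theta$. Fix open sets $A$ and $B$ with
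\[
\PP^1(\CC)=A\cup B,\qquad \overline A\cap\Theta=\emptyset,\qquad \overline B\subset\Omega .
\]
Note that $\Theta\subset B$, $\partial A\subset B$ and $\partial B\subset A$. Write $H^\infty$ for Banach spaces of bounded holomorphic sections, and define
\[
\delta:H^\infty(A,F)\oplus H^\infty(B,E)\to H^\infty(A\cap B,F),\qquad \delta(a,b)=a-\gamma b .
\]

By a \emph{constraint} we mean a holomorphic map $\ell$ to $\CC^r$ whose arguments are the values of a section of $\pi$ at finitely many points of $A$, and the values of a section of $q$ at finitely many points of $B$. It need only be defined near the values of $h$ and $\tau$. Its differential at $(h,\tau)$ is a linear map $d\ell$ from $H^\infty(A,F)\oplus H^\infty(B,E)$ to $\CC^r$.

\begin{proposition}\label{prop:glue}
Suppose that $(\delta,d\ell)$ is surjective. Then there is $\epsilon>0$ with the following property. Let $\chi\in\CC[t]$ satisfy $\sup_A|\chi-\chi_0|<\epsilon$, and let $\lambda\in\CC^r$ satisfy $|\lambda-\ell(h,\tau)|<\epsilon$. Then there are an algebraic section $h':\A^1\to Y$ of $\pi$ and a holomorphic section $\tau'$ of $q$ over $B$ such that
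\[
h'(t)=G(\tau'(t),\chi(t))\quad\text{on } B\setminus\{\infty\},\qquad \ell(h',\tau')=\lambda .
\]
\end{proposition}

\begin{proof}
A section of a holomorphic submersion over a non-compact Riemann surface has a fiberwise tubular neighborhood \cite[Section 3.3]{For}. We thus identify neighborhoods of $h(\overline A)$ and $\tau(\overline B)$ with neighborhoods of the zero sections of $F$ and $E$, by fiber-preserving maps tangent to the identity. In these coordinates, $(\xi,s)\mapsto G(\xi,\chi_0+s)$ is a holomorphic map $\Phi(t,w,s)$ with values in $F$. It is defined for $t$ near the compact set $\overline A\cap\overline B$ and for small $w\in E_t$ and $s\in\CC$. We have $\Phi(t,0,0)=0$ and $\partial_w\Phi(t,0,0)=\gamma$.

For small $a\in H^\infty(A,F)$, $b\in H^\infty(B,E)$ and $\kappa\in H^\infty(A\cap B,\cO)$, set
\[
\Psi(a,b,\kappa)=\bigl(a-\Phi(\,\cdot\,,b,\kappa),\ \ell(a,b),\ \kappa\bigr).
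\]
By the Cauchy estimates, $\Psi$ is a $C^1$ map of Banach spaces. Its derivative at the origin is surjective by assumption. By Graves' theorem \cite{Gra}, its image contains a neighborhood of $\Psi(0)=(0,\ell(h,\tau),0)$. Hence for small $\epsilon$ we can solve $\Psi(a,b,\kappa)=(0,\lambda,\chi-\chi_0)$.

Let $\tau'$ be the section given by $b$. The section of $\pi$ given by $a$ on $A$ agrees with $G(\tau',\chi)$ on $A\cap B$. The latter is defined on all of $B\setminus\{\infty\}$, however large $\chi$ is there. Together they form a holomorphic section $h'$ of $\pi$ over $\CC$. Near $\infty$, it is the composition of the holomorphic map $(\tau',\chi)$ to $\overline S\times\PP^1$ with the rational map $G$, which is defined along the image of the punctured neighborhood. So $h'$ is meromorphic at $\infty$, and therefore algebraic.
\end{proof}

Since $\Theta$ is connected and contains $\infty$, Runge's theorem shows that polynomials $\chi$ as in the proposition always exist.

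The next lemma uses the classical retraction method for Nash approximation, cf. \cite{DLS}.

\begin{lemma}\label{lem:nash}
Suppose that $\pi$ is surjective with connected general fiber. Let $Z\subset\CC$ be finite, and let $y_z\in\pi^{-1}(z)$ be given for $z\in Z$. Let $J\subset\CC$ be a simple polygonal arc containing $Z$. Then $\pi$ has a holomorphic section near $J$ which takes the values $y_z$, and whose image lies in an algebraic curve.
\end{lemma}

\begin{proof}
By Jouanolou's device \cite{Jou}, we may replace $Y$ by an affine-space bundle over it, and assume that $Y$ is closed in $\A^1\times\A^N$. The map $\pi$ has a local section through every point. Outside a finite subset of $\CC$ it is a topological fiber bundle with connected fibers. So there is a continuous section $\sigma$ over $J$ with the given values.

As $Y$ is affine, $T_{Y/\A^1}$ has an algebraic complement $\nu$ in the trivial bundle of rank $N$. The map $\nu\to\A^1\times\A^N$, $(y,v)\mapsto y+v$, is \'etale and injective along the zero section. It therefore maps a neighborhood of $\sigma(J)$ in $\nu$ biholomorphically onto a neighborhood of $\sigma(J)$ in $\CC\times\CC^N$. By Mergelyan's theorem and Lagrange interpolation, the latter contains the graph over $J$ of a polynomial map $\CC\to\CC^N$ which agrees with $\sigma$ on $Z$. Lift this graph to $\nu$ and project to $Y$.
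\end{proof}

\begin{proposition}\label{prop:lift}
Suppose that $\pi$ is surjective, and that its geometric generic fiber is irreducible and log rationally connected. Let $y_1,\dots,y_m\in Y(\CC)$ lie in distinct fibers. Then there are an integer $e\geq1$ and an $\A^1$-curve $f:\A^1\to Y$ through $y_1,\dots,y_m$ with $\pi f(u)=u^e$.
\end{proposition}

\begin{proof}
We enclose all poles of a rational section in one disc, and replace the section over this disc by a holomorphic one.

\bigskip
{\sc Step 1. Two sections.}

By spreading out a family of $\A^1$-curves on the geometric generic fiber, we get a variety $S$ over $\A^1$ and a morphism $G:S\times\A^1\to Y$ over $\A^1$ such that
\[
(G_0,G_1):S\to Y\times_{\A^1}Y,\qquad G_j=G(\,\cdot\,,j),
\]
is dominant. Replacing $S$ by a locally closed subvariety, we may assume that this map is \'etale. Let $O$ be its image.

A smooth projective model of the generic fiber of $\pi$ is rationally connected. It has a $\CC(t)$-point by \cite{GHS}, and such points are then Zariski dense by \cite[2.13]{KMM}. Hence $\pi$ has a rational section $h_0$ such that $(h_0(t_0),y_0)\in O$ for a general $t_0$ and some $y_0\in\pi^{-1}(t_0)$.

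Let $Z$ consist of $0$, the points $\pi(y_0),\dots,\pi(y_m)$, and the points where $h_0$ is not a morphism to $Y$. Lemma \ref{lem:nash} gives a section $h_1$ through $y_0,\dots,y_m$, defined on a connected neighborhood of an arc $J\supset Z$. The image of $(h_0,h_1)$ is dense in an irreducible algebraic curve $\Gamma\subset Y\times_{\A^1}Y$ which meets $O$. Let $C\subset S$ be the preimage of $\Gamma$. Outside a finite set $\Sigma\subset\CC$, the maps $C\to\Gamma\to\A^1$ are surjective finite unramified coverings. Choose a Jordan domain $D\supset J$ with piecewise smooth boundary, such that $h_1$ is holomorphic near $\overline D$ and $\partial D\cap\Sigma=\emptyset$.

\bigskip
{\sc Step 2. Base change.}

Let $e$ be the factorial of the degree of $C\to\A^1$. Pull back all the data along $u\mapsto u^e$, choose a point above each $y_i$, and keep the same notation. It now suffices to find a section of $\pi$ through the $y_i$. The new $D$ is again a Jordan domain, because the old one contained $0$. The covering $C$ now has trivial monodromy along $\partial D$ and around $\infty$.

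Let $\Theta$ be the union of $\partial D$ and a simple arc from $\partial D$ to $\infty$, running outside $\overline D$ and avoiding $\Sigma$. Put $D_1=D$ and $D_0=\CC\setminus(D\cup\Theta)$. On $D_j$ define $h=h_j$ and $\chi_0=j$. Let $\Omega$ be a thin regular neighborhood of $\Theta$. We require that it avoids $\Sigma$ and the points $\pi(y_i)$, and that it contains neither $D_0$ nor $D_1$.

The covering $C$ is trivial over $\Omega\setminus\{\infty\}$, so it has a section $\tau$ there which lifts $(h_0,h_1)$ near $\partial D$. We have $G_1\tau=h_1$ on the collar $\Omega\cap D_1$. Since $h_0$ is rational, $G_0\tau=h_0$ holds on all of $\Omega\setminus\{\infty\}$. Thus $G(\tau,\chi_0)=h$ on $\Omega\setminus\Theta$.

\bigskip
{\sc Step 3. The model at infinity.}

Replace $S$ by its component containing the image of $\tau$. Choose a smooth projective variety $\widehat S$ over $\PP^1$ which contains $S$ as the complement of a divisor. Let $H$ be the union of those boundary components which do not lie over $\infty$. Being a single-valued branch of an algebraic curve, $\tau$ extends to a section of $\widehat S$ over $\Omega$.

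If $\tau(\infty)\in H$, then blowing up this point lowers the intersection multiplicity of $\tau$ with the strict transform of $H$. So we may assume that $\tau(\infty)\notin H$. Let $\overline S$ be the smooth locus of $\widehat S\setminus H\to\PP^1$. It contains the section $\tau$, and its part over $\A^1$ is $S$. We have obtained a gluing datum.

\bigskip
{\sc Step 4. The linear problem.}

Let $\ell$ record the values of a section at the points $\pi(y_i)\in A\cap D_1$, in local coordinates on the fibers. By Proposition \ref{prop:glue}, it remains to show that $(\delta,d\ell)$ is surjective.

Since $(G_0,G_1)$ is \'etale, over $\Omega\setminus\{\infty\}$ we have $E=E_0\oplus E_1$ with $E_j=\ker dG_{1-j}$. Each $E_j$ is defined algebraically along $C$, so it extends to a subbundle of $E$ over $\Omega$. Over $\Omega\cap D_j$, the map $\gamma$ kills $E_{1-j}$ and identifies $E_j$ with $F$. Hence $E_j$ and $F|_{D_j}$ glue to a vector bundle $\cE_j$ on the non-compact Riemann surface $\Omega\cup D_j$.

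Let $c\in H^\infty(A\cap B,F)$. Put $A_j=A\cap D_j$ and $B_j=B\cup(\Omega\cap D_{1-j})$, so that $A_j\cap B_j=A_j\cap B$. The open set $A_j\cup B_j\subset\Omega\cup D_j$ is Stein. Therefore
\[
c=a_j-\gamma b_j\quad\text{on } A_j\cap B
\]
for holomorphic sections $a_j$ of $F$ on $A_j$ and $b_j$ of $E_j$ on $B_j$. Since $\partial A_j\subset B$, this equation shows that $a_j$ is bounded. Since $\overline B\setminus B_j\subset A_j$, it also shows that $b_j$ is bounded on $B$. With $a=a_j$ on $A_j$ and $b=b_0+b_1$ on $B$, we get $\delta(a,b)=c$.

Finally, we may add to $(a_1,b_1)$ any global section of $\cE_1$. As $\Omega\cup D_1$ is Stein, such sections take arbitrary values at the points $\pi(y_i)$. This proves the surjectivity.
\end{proof}

\begin{corollary}\label{cor:points}
Every finite subset of a smooth log rationally connected variety $U$ lies on one $\A^1$-curve.
\end{corollary}

\begin{proof}
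Apply Proposition \ref{prop:lift} to $Y=U\times\A^1$.
\end{proof}

\section{The logarithmic rational quotient}\label{sec:quotient}

Let $U$ be a smooth variety of dimension $n$. Fix a countable algebraically closed field $k\subset\CC$ and a model of $U$ over $k$. A complex point of a $k$-variety is called \emph{generic} if it lies over the generic point. Very general points are generic, and any two generic points are conjugate under $\operatorname{Aut}(\CC/k)$.

We write $k(x)$ and $k(f)$ for the fields of definition over $k$ of a point $x$ and of an $\A^1$-curve $f$. Each $f$ is the member at a generic point of a family over a $k$-variety with function field $k(f)$. The \emph{locus} of a point over an algebraically closed subfield of $\CC$ is the smallest closed subvariety defined over that field which contains it. Put
\[
d=\max\{\trdeg_{k(x)}k(x,z)\ :\ x\text{ is generic and } x\sim z\}.
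\]

The next proposition says that a chain of two $\A^1$-curves sweeps out no more dimensions than a single curve can.

\begin{proposition}\label{prop:compose}
Let $f$ and $g$ be $\A^1$-curves on $U$ such that $x=f(0)$ and $y=f(1)=g(0)$ are generic. Suppose that $k(f)$ and $k(g)$ are algebraically independent over $k(y)$. Then $z=g(1)$ satisfies $\trdeg_{k(x)}k(x,z)\leq d$.
\end{proposition}

\begin{proof}
We move $f$ along deformations of $g$.

\bigskip
{\sc Step 1. The gluing datum.}

View $f$ and $g$ as generic points of smooth $k$-varieties $M$ and $N$ which parametrize families of $\A^1$-curves. Choose a transcendence basis of $k(g)$ over $k(y)$. After shrinking $N$, it defines a map $\theta:N\to\A^m$ such that $(\ev_0,\theta):N\to U\times\A^m$ is \'etale. By independence, $p=(f,\theta(g))$ is a generic point of $P=M\times\A^m$. The $k$-scheme
\[
S=\{(f',w,t,g')\in M\times\A^m\times\A^1\times N\ :\ g'(0)=f'(t),\ \theta(g')=w\}
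\]
is \'etale over $P\times\A^1$. We replace it by its component containing $\xi=(p,1,g)$. Put $Y=U\times\A^1$ and
\[
G\bigl((f',w,t,g'),s\bigr)=(g'(s),t).
\]

Replacing every $f'(t)$ by $f'(t^e)$ does not change $x$, $y$ or $z$. By Abhyankar's lemma, we may thus assume that the normalization $\widehat S$ of $P\times\PP^1$ in $S$ is \'etale over the generic point of $P\times\{\infty\}$. By Zariski's main theorem, $S$ is open in $\widehat S$. Let $\overline S$ be obtained from $\widehat S$ by removing the non-\'etale locus and the closure of $\widehat S|_{P\times\A^1}\setminus S$. The image of the removed set is a closed $k$-subset of $P\times\PP^1$ which does not contain $P\times\{\infty\}$. As $p$ is generic, $\overline S$ restricts to a finite unramified covering of $\{p\}\times(\PP^1\setminus\Sigma)$ for some finite set $\Sigma\subset\CC$.

The differentials of the maps $\ev_t:M\to U$ define a bundle map
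\[
\widetilde\gamma:T_pP\otimes\cO_{\A^1}\to f^*T_U .
\]
It is surjective at $t=1$ by generic smoothness, since $y$ is generic. So it is surjective outside a finite set $\Sigma'\not\ni1$. Let $\Theta$ be a simple arc from $1$ to $\infty$ which avoids $0$, $\Sigma'$ and $\Sigma\setminus\{1\}$. The germ at $\xi$ of a section of $\overline S$ over $\{p\}\times\PP^1$ continues along $\Theta$ to a section $\tau$ on a neighborhood $\Omega$, which we take disjoint from $\Sigma'\cup\{0\}$. With $h(t)=(f(t),t)$ and $\chi_0=0$, this is a gluing datum. Here $E=T_pP\otimes\cO_\Omega$, and $\gamma$ is the restriction of $\widetilde\gamma$.

\bigskip
{\sc Step 2. The linear problem.}

On the Stein set $\Omega\setminus\{\infty\}$, the surjection $\widetilde\gamma$ has a holomorphic right inverse $\rho$. Given $c\in H^\infty(A\cap B,F)$, the vanishing of $H^1(\PP^1,\cO)$ gives $\rho c=\widetilde a-b$ for $T_pP$-valued holomorphic functions $\widetilde a$ on $A$ and $b$ on $B$. They are bounded, because $\partial A\subset B$ and $\partial B\subset A$. Then $\delta(\widetilde\gamma\widetilde a,b)=c$, so $\delta$ is surjective.

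Let $r=\trdeg_kk(x,z)$. Choose rational functions $\ell_1,\dots,\ell_r$ on $U\times U$, defined over $k$ and regular at $(x,z)$, whose values there are algebraically independent over $k$. We take the first $n$ of them to depend only on the first factor. Define the constraint
\[
\ell(h',\tau')=\bigl(\ell_i\bigl(h'(0),\,G(\tau'(1),1)\bigr)\bigr)_{i=1}^r,
\]
where the fibers of $Y$ are identified with $U$.

Let $S_1$ be the fiber of $S$ over $t=1$. For a constant vector $v\in T_pP=T_\xi S_1$, the pair $(\widetilde\gamma v,v)$ lies in $\ker\delta$. On these pairs, $d\ell$ is the differential at $\xi$ of the rational map
\[
S_1\dashrightarrow\A^r,\qquad (f',w,1,g')\mapsto\bigl(\ell_i(f'(0),g'(1))\bigr)_i .
\]
This map is defined over $k$. The point $\xi$ is generic in its component of $S_1$, and its image is generic in $\A^r$. So the differential is surjective, and hence so is $(\delta,d\ell)$.

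\bigskip
{\sc Step 3. Conclusion.}

The point $1$ lies in the unbounded component of $\CC\setminus\overline A$. By Runge's theorem, there are polynomials $\chi$ with $\chi(1)=1$ which are arbitrarily small on $A$. Apply Proposition \ref{prop:glue} to such a $\chi$, and to a point $\lambda$ whose coordinates are algebraically independent over $k$. We get an $\A^1$-curve $h'$ on $U$ with $h'(1)=G(\tau'(1),1)$, and so $\ell_i(h'(0),h'(1))=\lambda_i$ for all $i$. Thus $h'(0)$ is generic and $\trdeg_kk(h'(0),h'(1))\geq r$. The definition of $d$ gives $r\leq n+d$.
\end{proof}

We also need the usual freeness of curves through generic points, cf. \cite[Section 5]{KM} and \cite{CZ19}.

\begin{lemma}\label{lem:free}
Let $f$ be an $\A^1$-curve on $U$.
\begin{enumerate}
\item If $f(0)$ is generic, then $f$ belongs to a family over a smooth $k$-variety on which $\ev_0$ and $\ev_1$ are both smooth.
\item If $(f(2),f(3))$ is generic in $U\times U$, then $f$ belongs to such a family on which $(\ev_0,\ev_1)$ is smooth.
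\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be a smooth projective compactification of $U$ over $k$, with simple normal crossings boundary $\Delta=\sum\Delta_i$. Extend $f$ to $\bar f:\PP^1\to X$, and write $\bar f^*\Delta_i=c_i[\infty]$. These equalities of divisors define a locally closed $k$-subscheme $H$ of $\operatorname{Hom}(\PP^1,X)$. Infinitesimal deformations preserving them exist locally on $\PP^1$, and form torsors under $\cN=\bar f^*T_X(-\log\Delta)$. Thus $T_{\bar f}H=H^0(\cN)$, and $H$ is smooth at $\bar f$ if $H^1(\cN)=0$.

In case (1), apply generic smoothness to the locus of $\bar f$ over $k$. It shows that $H^0(\cN)\to\cN|_0$ is surjective, so all summands of $\cN$ have degree at least $0$. In case (2), it shows that $H^0(\cN)\to\cN|_2\oplus\cN|_3$ is surjective, so they have degree at least $1$. Hence $H$ and the stated evaluation maps are smooth at $\bar f$.
\end{proof}

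For $x\in U(\CC)$, let $L(x)$ be the Zariski closure in $U$ of $\{z: x\sim z\}$. It contains every $\A^1$-curve through $x$.

\begin{proposition}\label{prop:quotient}
There are a dense open subset $V\subset U$ and a dominant morphism $\varphi:V\to Q$, both defined over $k$, such that for every generic $x$
\[
\varphi^{-1}(\varphi(x))=L(x)=\{z:x\sim z\}.
\]
This is a smooth, irreducible, log rationally connected, closed subvariety of $U$.
\end{proposition}

\begin{proof}
We first construct $\varphi$ as a rational map, and then show that it is defined along $L(x)$.

\bigskip
{\sc Step 1. The variety $L(x)$ is irreducible of dimension $d$.}

Choose an $\A^1$-curve $f_0$ such that $x=f_0(0)$ and $f_0(1)$ realize the maximum $d$. Put $f(t)=f_0(st)$ with $s$ transcendental over $k(f_0)$, and put $y=f(1)$. Then $y$ specializes over $\overline{k(x)}$ to both $x$ and $f_0(1)$. So $y$ is generic, and its locus $\Lambda$ over $\overline{k(x)}$ has dimension $d$. The conjugates of $y$ over $\overline{k(x)}$ are dense in $\Lambda$, whence $\Lambda\subset L(x)$.

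We claim that $L(y)\subset\Lambda$. Let $g_0$ be an $\A^1$-curve with $g_0(0)=y$. Put $g(t)=g_0(s't)$ with $s'$ transcendental over $k(g_0)$. The locus $Z$ of $g(1)$ over $\overline{k(y)}$ contains $y$ and $g_0(1)$. Apply to $g$ an automorphism of $\CC$ over $\overline{k(y)}$ which makes it independent of $f$ over $k(y)$. This does not change $Z$, which is now also the locus of $g(1)$ over $\overline{k(f)}$. Hence the locus $\Lambda'$ of $g(1)$ over $\overline{k(x)}$ contains $Z$. It therefore contains $y$, and so contains $\Lambda$. By Proposition \ref{prop:compose}, $\dim\Lambda'\leq d$. Thus $\Lambda'=\Lambda$ and $g_0(1)\in\Lambda$, which proves the claim.

We have shown that $L(y)\subset\Lambda\subset L(x)$. Since $x$ and $y$ are conjugate, so are $L(x)$ and $L(y)$. It follows that $L(y)=\Lambda=L(x)$.

\bigskip
{\sc Step 2. The rational map.}

The variety $L(x)$ is stable under $\operatorname{Aut}(\CC/k(x))$, so its field of definition over $k$ lies in $k(x)$. Write this field as $k(b)$, where $b$ is a generic point of an affine $k$-variety $Q$. We obtain a rational map $\varphi:U\dashrightarrow Q$ over $k$ with $\varphi(x)=b$. Let $V$ be its domain of definition. An automorphism of $\CC$ over $k$ preserves $L(x)$ if and only if it fixes $b$. So a generic point $x'$ satisfies $\varphi(x')=b$ if and only if $L(x')=L(x)$.

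Generic points of $U$ are dense in $\varphi^{-1}(b)$, because $b$ is generic. Each such point $x'$ lies in $L(x')=L(x)$. Conversely, the conjugates of $y$ over $\overline{k(x)}$ are dense in $L(x)$ and lie in $\varphi^{-1}(b)$. Therefore
\begin{equation}\label{equ:fiber}
\varphi^{-1}(\varphi(x))=L(x)\cap V .
\end{equation}
By conjugation, this holds for every generic point of $U$.

The pair $(x,y)$ has locus $L(x)\times L(x)$ over $\overline{k(b)}$, and it is joined by the curve $f$, which lies in $L(x)$. Let $\widetilde L\to L(x)$ be a projective resolution defined over $\overline{k(b)}$. The curve $f$ lifts to $\widetilde L$ by properness. Spreading out the lift over $\overline{k(b)}$ shows that $\widetilde L$ is log rationally connected. By Corollary \ref{cor:points}, we conclude that $x\sim z$ for every $z\in L(x)$.

\bigskip
{\sc Step 3. Regularity along $L(x)$.}

Let $z\in L(x)$, and choose an $\A^1$-curve sending $0$ to $x$ and $1$ to $z$. Put it in a family over a $k$-variety $H$ as in Lemma \ref{lem:free}(1), and shrink $H$ so that $\ev_0(H)\subset V$. For a generic member $f'$ of this family, both $f'(0)$ and $f'(1)$ are generic. By \eqref{equ:fiber} they have the same image in $Q$. So the rational map $\varphi\circ\ev_1$ coincides with the morphism $\varphi\circ\ev_0$.

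As $\ev_1$ is smooth, the polar divisor of the pullback to $U$ of any regular function on $Q$ is disjoint from $\ev_1(H)$. Since $Q$ is affine, this gives $z\in V$. Thus $L(x)=\varphi^{-1}(b)$. This fiber is smooth by generic smoothness, and it is log rationally connected by Step 2.
\end{proof}

\section{$\A^1$-connected components}\label{sec:components}

We keep the notation of Section \ref{sec:quotient}. To separate $L(x)$ from its complement in $\A^1$-homotopy theory, we map $U$ to an $\A^1$-invariant sheaf. In the following construction $U$, $V$ and $Q$ denote the models over $k$.

\begin{construction}\label{con:sheaf}
Let $V_\eta\subset U$ be the set of scheme-theoretic points of $V$ lying over the generic point of $Q$. It is stable under generization. For a $k$-scheme $W$ and $k$-morphisms $\alpha,\alpha':W\to U$, write $\alpha\equiv\alpha'$ if at every point $w\in W$ one of the following holds:
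\begin{itemize}
\item neither $\alpha(w)$ nor $\alpha'(w)$ lies in $V_\eta$;
\item both lie in $V_\eta$, and $\varphi\alpha=\varphi\alpha'$ as maps $\spec\kappa(w)\to Q$.
\end{itemize}
This equivalence relation is preserved by pullback, and it can be tested after pullback along any surjective morphism. Let $\cF$ be the \'etale sheafification of the separated presheaf $W\mapsto U(W)/{\equiv}$.
\end{construction}

A section of $\cF$ over $W$ is represented by an \'etale covering $W'\to W$ and a morphism $\alpha:W'\to U$ such that
\begin{equation}\label{equ:cocycle}
\alpha\circ\pr_1\equiv\alpha\circ\pr_2\quad\text{on } W'\times_WW'.
\end{equation}
Equality of two sections can again be tested after any surjective base change.

\begin{proposition}\label{prop:invariant}
For every $k$-scheme $W$, the map $\cF(W)\to\cF(W\times\A^1)$ is bijective.
\end{proposition}

\begin{proof}
Call $\sigma\in\cF(W\times\A^1)$ \emph{constant} if it is the pullback of its restriction to $W\times\{0\}$. We must show that every $\sigma$ is constant.

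\bigskip
{\sc Step 1. Reduction to the complex line.}

Constancy can be tested after surjective base change, so we may assume that $W=\spec K$ with $K$ algebraically closed. The data representing $\sigma$ are defined over a countable algebraically closed subfield of $K$ containing $k$, and this subfield embeds in $\CC$ over $k$. So we may assume that $K=\CC$.

Now $\sigma$ is given by an \'etale surjection $p:C\to\A^1_\CC$ of finite type, and a morphism $\alpha:C\to U$ satisfying \eqref{equ:cocycle}. If $\alpha(C)$ does not meet $V_\eta$, then $\sigma$ is constant. Otherwise some generic point of $C$ maps to $V_\eta$. By \eqref{equ:cocycle}, all generic points of $C$ then do, and $\varphi\alpha$ descends to a point $\beta\in Q(\CC(t))$ lying over the generic point of the $k$-variety $Q$.

\bigskip
{\sc Step 2. A fibration over the line.}

Let $Y_0\subset U\times_k\A^1_\CC$ be the closure of $V\times_{Q,\beta}\spec\CC(t)$. The latter is a base change of the generic fiber of $\varphi$. By Proposition \ref{prop:quotient}, it is closed in $U_{\CC(t)}$, smooth, geometrically irreducible, and geometrically log rationally connected. Let $Y_1\to Y_0$ be a projective resolution which is an isomorphism over the smooth locus. Let $Y\subset Y_1$ be the open set where the projection $\pi$ to $\A^1$ is smooth. The varieties $Y$, $Y_1$ and $Y_0$ have the same generic fiber.

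The morphism $(\alpha,p):C\to Y_0$ lifts to $Y_1$ by properness. Since $p$ is \'etale, $d\pi$ is surjective along the lift, which therefore lands in $Y$. Hence $\pi:Y\to\A^1$ is surjective.

\bigskip
{\sc Step 3. Lifting the homotopy.}

For all but countably many $t_0\in\CC$, the point $b=\beta(t_0)$ is generic in $Q$ and $\pi^{-1}(t_0)=\varphi^{-1}(b)$. Fix such a $t_0$, and a generic point $x$ of $U$ in this fiber. Proposition \ref{prop:lift} gives an $\A^1$-curve $f$ on $U$ through $x$, with $\varphi f(u)=\beta(u^e)$ as rational maps. But every $\A^1$-curve through $x$ lies in $L(x)=\varphi^{-1}(b)$. So $\beta$ is the constant map with value $b$.

Thus $\alpha$ sends the generic points of $C$ into $L(x)$. Since $L(x)$ is closed in $U_\CC$, it contains the image of all of $C$. Therefore $\sigma$ is the class of the constant map with value $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:components}]
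Take $\varphi$ from Proposition \ref{prop:quotient}, and let $x$ be generic. That proposition gives the properties of $L=L(x)$ and the equivalence of (1) and (2). Clearly (2) implies (3), and (3) implies both (4) and (5) by (P1).

Suppose that (4) or (5) holds. By Proposition \ref{prop:invariant} and (P2), the points $x$ and $z$ have the same image in $\cF(\CC)$. Since $x$ lies over $V_\eta$, this means that $z\in V$ and $\varphi(z)=\varphi(x)$, which is (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:components}, each of (1), (3) and (4) implies that $L=U$, and hence implies (5). The implication (5)$\Rightarrow$(6) is Corollary \ref{cor:points}. The implications (6)$\Rightarrow$(4) and (2)$\Rightarrow$(1) are trivial. It remains to deduce (2) and (3) from (6).

Let $x,z\in U(\CC)$ be arbitrary, and let $(x',z')$ be generic in $U\times U$. Take an $\A^1$-curve through these four points. After composing it with an interpolating polynomial, we may assume that it sends $0,1,2,3$ to $x,z,x',z'$. By Lemma \ref{lem:free}(2), it belongs to a family on which $(\ev_0,\ev_1)$ is smooth. A finite disjoint union $H$ of such families gives a smooth surjection $H\to U\times U$. Hence any two morphisms $W\to U$ are, \'etale locally on $W$, the two ends of a homotopy. Now (2) and (3) follow from (P1).
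\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first two assertions follow from Theorem \ref{thm:main}. In particular, there is a family over a smooth variety $M$ such that $\ev_0$ is constant and $M\times\A^1\to U$ is dominant. The induced map on fundamental groups is trivial, and its image has finite index by dominance. So $\Pi=\pi_1(U(\CC))$ is finite, and the universal cover is an algebraic $\Pi$-torsor over $U$.

We finish as in \cite[Section 4.1]{AM}. The \'etale classifying space of $\Pi$ is $\A^1$-local \cite[\S 4, Proposition 3.1]{MV}. Since $\piN(U)$ is a point, the torsor is Nisnevich locally trivial, and so it has a rational section. As it is connected, $\Pi$ is trivial.
\end{proof}

\begin{remark}
The first two assertions of Corollary \ref{cor:main} hold over any algebraically closed field $K$ of characteristic zero. Choose a countable algebraically closed subfield $k\subset K$ over which $U$ and the given points are defined, and embed $k$ in $\CC$. Proposition \ref{prop:invariant} applies to $K$-schemes, so the two projections $U_K\times_K U_K\to U$ define the same section of $\cF$. This forces $Q$ to be a point. The required curves and families then exist over $\CC$, and hence over $k$ by specialization.

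We make no claim about points over fields which are not algebraically closed. In particular, we do not assert that $U$ is $\A^1$-chain connected in the sense of \cite{AM}, which is a condition over all finitely generated extensions.
\end{remark}

\end{document}
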